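\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\kk}{\mathbf k}
\newcommand{\jj}{\mathbf j}
\newcommand{\g}{\mathbf g}
\newcommand{\h}{\mathbf h}
\newcommand{\cu}{\square}
\newcommand{\ep}{\varepsilon}
\newcommand{\indc}{\mathbf 1}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sO}{\mathsf O}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}
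\newcommand{\sD}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\step}[1]{\par\smallskip\emph{Step #1.}}

\title[The vanishing diffusivity limit]{The vanishing diffusivity limit in self-similar incompressible random flows in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Brownian particle is carried by a time-independent incompressible random flow in~$\Rd$ whose stream matrix is self-similar with Hurst exponent~$\gamma>0$. For small~$\gamma$, in three dimensions and more generally for all~$d\geq2$, we prove that the superdiffusively rescaled particle converges to a self-similar Markov process which does not depend on the molecular diffusivity. The flow need not be Gaussian. In almost every flow, solutions of the advection-diffusion equation converge as the diffusivity vanishes, and the limit dissipates every nonzero initial datum. We follow the derivative with respect to the diffusivity from scale to scale, with errors proportional to this derivative, and show that the flow contracts it.
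\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brownian motion in a self-similar incompressible flow}

Let~$\kk$ be a random field of antisymmetric matrices on~$\Rd$, $d\geq2$, which is self-similar with Hurst exponent~$\gamma>0$. Its divergence is an incompressible velocity field. A particle with molecular diffusivity~$\nu>0$ which is carried by this field formally solves
\begin{equation*}
dX_t=(\nabla\cdot\kk)(X_t)\,dt+\sqrt{2\nu}\,dW_t\,.
\end{equation*}
The velocity is a distribution, and~$X$ is defined as the diffusion with generator
\begin{equation*}
L_\nu\coloneqq\nabla\cdot(\nu I+\kk)\nabla\,.
\end{equation*}

Eddies of every size enhance the diffusivity of the particle. Renormalization group computations of Bouchaud, Comtet, Georges and Le Doussal~\cite{BCGLD} and of Honkonen and Karjalainen~\cite{HK}, reviewed in~\cite[Section~4.3]{BG}, predict that its large-scale behavior is governed by a nontrivial fixed point. At this fixed point the particle travels a distance~$t^{1/(2-\gamma)}$ in time~$t$, and the value of~$\nu$ is forgotten.

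For small~$\gamma$, Armstrong, Bou-Rabee and Kuusi~\cite{ASD} proved that this exponent is correct. They showed that, at each length scale,~$L_\nu$ is close to a multiple of the Laplacian. The relative error is small with~$\gamma$, but it does not decrease with the scale. Their estimates therefore leave open whether the rescaled particle converges, and whether its limit points depend on~$\nu$.

We answer both questions under the assumptions of~\cite{ASD}. By self-similarity, observing the particle at distance~$3^N$ and time~$3^{(2-\gamma)N}$ amounts to replacing~$\nu$ by~$3^{-\gamma N}\nu$. We prove that the diffusion has a limit as~$\nu\to0$ in a fixed realization of the flow. The limit remains random, although the noise which drives it has been removed.

\subsection{The model}

Fix~$\gamma\in(0,\frac14]$ and~$c_*>0$, and write~$\cu_n\coloneqq(-\frac123^n,\frac123^n)^d$. Let~$(\jj_n)_{n\in\Z}$ be independent random fields of antisymmetric matrices such that~$\jj_n$ has the law of~$3^{\gamma n}\jj_0(3^{-n}\,\cdot)$. The hypotheses are those of~\cite{ASD}.
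\begin{enumerate}[label=(\textbf{J\arabic*})]
\item\label{J1} The field~$\jj_0$ is centered and stationary, and its range of dependence is~$\sqrt d$.
\item\label{J2} It is locally~$C^{1,1}$ and, for every~$t\geq1$,
\begin{equation*}
\P\bigl[\|\jj_0\|_{L^\infty(\cu_0)}+\sqrt d\,\|\nabla\jj_0\|_{L^\infty(\cu_0)}+d\,\|\nabla^2\jj_0\|_{L^\infty(\cu_0)}>t\bigr]\leq e^{-t^2}\,.
\end{equation*}
\item\label{J3} For every signed permutation matrix~$R$, the fields~$R^t\jj_0(R\,\cdot)R$ and~$-\jj_0$ have the law of~$\jj_0$.
\item\label{J4} For every unit vector~$e$, we have~$\E\bigl[|(\nabla\Delta^{-1}\nabla\cdot(\jj_0e))(0)|^2\bigr]=c_*\log3$.
\end{enumerate}
The \textbf{stream matrix} is~$\kk\coloneqq\sum_{n\in\Z}(\jj_n-\jj_n(0))$. Fractional Gaussian fields are included. Adding a constant antisymmetric matrix to~$\kk$ does not change~$L_\nu$, and~$\kk$ is stationary modulo constants. The \textbf{effective diffusivity} at scale~$3^n$ identified in~\cite{ASD} is
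\begin{equation*}
s_n\coloneqq\bigl(\nu^2+c_*\gamma^{-1}3^{2\gamma n}\bigr)^{1/2}\,.
\end{equation*}
The symbols~$\P$ and~$\E$ refer to the flow. The \textbf{quenched} law of~$X$ started at~$x$ is~$\mathbf P_x^\nu$, and its \textbf{annealed} law is~$\E[\mathbf P^\nu_x]$.

\subsection{The scaling limit}

\begin{theoremA}[Scaling limit]\label{t.A}
Assume~\ref{J1}--\ref{J4}. There exist~$\gamma_0(d,c_*)>0$,~$C(d,c_*)<\infty$ and~$c(d)>0$ such that, if~$\gamma\leq\gamma_0$, then almost every flow determines a conservative Feller process~$Z$ on~$\Rd$ with continuous paths, whose laws~$(\mathbf P_x)_{x\in\Rd}$ have the following properties.
\begin{enumerate}[label=(\roman*)]
\item \underline{\emph{Convergence}}: If~$\nu_k>0$ and~$\sum_k\nu_k^c<\infty$, then, almost surely,~$\mathbf P^{\nu_k}_{x_k}\to\mathbf P_x$ weakly on~$C([0,\infty),\Rd)$ whenever~$x_k\to x$. In particular,~$\mathbf P_x^\nu\to\mathbf P_x$ in probability as~$\nu\to0$. For every fixed~$\nu>0$, the annealed law of~$(3^{-N}X_{3^{(2-\gamma)N}t})_{t\geq0}$, with~$X_0=0$, converges to~$\E[\mathbf P_0]$ as~$N\to\infty$.
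\item \underline{\emph{Invariance}}: Lebesgue measure is invariant for~$Z$. Under~$\E[\mathbf P_0]$, the process~$(3^{-1}Z_{3^{2-\gamma}t})_{t\geq0}$ has the law of~$Z$.
\item \underline{\emph{Anomalous scaling}}: With~$\mathsf R(t)\coloneqq(c_*^{1/2}\gamma^{-1/2}t)^{1/(2-\gamma)}$, we have, for every~$t>0$,
\begin{equation*}
\E\Bigl[\bigl|\mathbf E_0[|Z_t|^2]-2d\,\mathsf R(t)^2\bigr|+\bigl|\mathbf E_0[Z_t]\bigr|^2\Bigr]\leq C\gamma^{1/2}|\log\gamma|^{9/2}\,\mathsf R(t)^2\,.
\end{equation*}
Almost surely,~$\mathbf P_0$ is singular with respect to every Brownian law with nonzero covariance.
\end{enumerate}
\end{theoremA}

If the law of~$\kk$ is self-similar under all dilations, as in the fractional Gaussian case, then~$N$ may tend to infinity through the real numbers in~(i).

\subsection{Anomalous dissipation}

For~$\vartheta_0\in L^2(\Rd)$, let~$\vartheta^\nu$ be the finite-energy solution of the advection-diffusion equation~$\partial_t\vartheta^\nu=L_\nu\vartheta^\nu$ with initial datum~$\vartheta_0$. Let~$(T_t)_{t\geq0}$ be the semigroup of~$Z$.

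\begin{theoremA}[Selection and anomalous dissipation]\label{t.B}
Under the hypotheses of Theorem~\ref{t.A}, almost surely, the following statements hold for all~$\vartheta_0\in L^2(\Rd)$ and~$t>0$.
\begin{enumerate}[label=(\roman*)]
\item \underline{\emph{Selection}}: As~$\nu\to0$, the solution~$\vartheta^\nu(t)$ converges to~$T_t\vartheta_0$ in~$L^2(\Rd)$.
\item \underline{\emph{Anomalous dissipation}}: If~$\vartheta_0\neq0$, then
\begin{equation*}
\lim_{\nu\to0}2\nu\int_0^t\!\!\int_{\Rd}|\nabla\vartheta^\nu|^2=\|\vartheta_0\|_{L^2}^2-\|T_t\vartheta_0\|_{L^2}^2>0\,.
\end{equation*}
\end{enumerate}
\end{theoremA}

No subsequence of diffusivities is taken in Theorem~\ref{t.B}.

\subsection{Decorrelation of solutions and adjoint solutions}

The adjoint~$L_\nu^*$ is obtained by replacing~$\kk$ by~$-\kk$. If~$-L_\nu u=f$ and~$-L_\nu^*w=g$ in a cube, with zero boundary values, then
\begin{equation}\label{e.derivative}
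\nu\,\partial_\nu\int gu=-\nu\int\nabla u\cdot\nabla w\,.
\end{equation}
The energies~$\nu\int|\nabla u|^2$ and~$\nu\int|\nabla w|^2$ remain of order one as~$\nu\to0$. Convergence will follow from the fact that the two gradients become orthogonal.

To state this, let~$Q$ be a cube of side~$r=3^n$. We write~$\|\cdot\|_{\underline L^2(Q)}$ for the volume-normalized norm and~$[\g]_Q\coloneqq s_n^{-1}r^{1/2}[\g]_{C^{0,1/2}(Q)}$ for a vector field~$\g$. We measure the energy, the regularity and the source of a function~$u\in H^1(Q)$ by
\begin{gather*}
\sG_Q(u)\coloneqq(\nu/s_n)^{1/2}\|\nabla u\|_{\underline L^2(Q)}\,,\qquad
\sH_Q(u)\coloneqq r^{-1/2}[u]_{C^{0,1/2}(Q)}\,,\\
\sF_Q(u)\coloneqq\inf\bigl\{[\g]_Q:-L_\nu u=\nabla\cdot\g\text{ in }Q\bigr\}\,.
\end{gather*}
Let~$\sN_Q\coloneqq\sG_Q+\sH_Q+\sF_Q$, and define~$\sN^*_Q$ in the same way with~$L_\nu^*$. With~$9Q$ the concentric cube of side~$9r$, set
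\begin{equation*}
\Theta(Q)\coloneqq\sup\biggl\{\frac\nu{s_n}\biggl|\fint_Q\nabla u\cdot\nabla w\biggr|\,:\,\sN_{9Q}(u)\leq1,\ \sN^*_{9Q}(w)\leq1\biggr\}\,.
\end{equation*}

\begin{theoremA}[Decorrelation estimate]\label{t.C}
Assume~\ref{J1}--\ref{J4}. For every~$\eta\in(0,1]$, there exist~$\gamma_0(\eta,d,c_*)>0$ and~$C(\eta,d,c_*)<\infty$ such that, if~$\gamma\leq\gamma_0$ and~$p\coloneqq\lceil\gamma^{-2/3}\rceil$, then, for every~$\nu>0$ and~$m\in\Z$,
\begin{equation*}
C^{-1}\Bigl(\frac\nu{s_m}\Bigr)^{2+\eta}\leq\E[\Theta(\cu_m)]\leq\|\Theta(\cu_m)\|_{L^p(\P)}\leq C\Bigl(\frac\nu{s_m}\Bigr)^{2-\eta}\,.
\end{equation*}
\end{theoremA}

The exponent two agrees with the formal computation~$\nu\,\partial_\nu\log s_m=(\nu/s_m)^2$.

\subsection{Overview of the proofs}

We borrow the strategy from the construction, by Armstrong, Bou-Rabee and Kuusi, of the scaling limit in a log-correlated potential~\cite[Section~8]{ABK}. When the homogenization error does not vanish, two regularizations cannot be compared by estimating each of them separately. They estimate instead the difference of the two energies, with errors \emph{proportional to the size of this difference}. Independence gives such an estimate for affine data, and affine approximation transfers it to general solutions.

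In~\cite{ABK}, the difference is measured by the optimal comparison constants of two Dirichlet forms. It is reduced to a scalar, which is then fixed by the normalization of time. Our operators are not symmetric, so this ordering is not available, and the remaining scalar has to decay by itself. The proof has four steps.

\begin{enumerate}
\item \textbf{Affine approximation (Sections~\ref{s.cube}--\ref{s.affine}).} We deduce from the main theorems of~\cite{ASD} that, with high probability, every solution in~$9\cu_m$ is close in mean square to an affine function on each of the subcubes of side~$3^n$. Here~$m-n$ can be almost as large as~$\gamma^{-1}$.

\item \textbf{Averaging with relative errors (Section~\ref{s.average}).} Let~$\nabla_nu$ and~$\nabla_nw$ be the slopes of these affine functions. We resample the large-scale fields separately for each subcube, and obtain a deterministic number~$b_n$ such that
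\begin{equation*}
\frac\nu{s_n}\fint_{\cu_m}\nabla u\cdot\nabla w\approx b_n\fint_{\cu_m}\nabla_nu\cdot\nabla_nw\,.
\end{equation*}
The error is a small multiple of the size of~$\Theta$. The problem is thus reduced to the sequence~$(b_n)$.

\item \textbf{Contraction (Section~\ref{s.contraction}).} Let~$u$ and~$w$ have the same affine boundary values, with unit slope~$e$, and let~$s_m/s_n\approx1+\kappa$ with~$\kappa$ small. The fields at the intermediate scales push~$\nabla_nu$ and~$\nabla_nw$ away from~$e$ in opposite directions, by~$\kappa$ in mean square. We prove this by reversing the sign of one field at a time. The mean of~$\nabla_nu\cdot\nabla_nw$ is then about~$1-\kappa$, so that~$b_m\approx(1-2\kappa)b_n$. This gives Theorem~\ref{t.C}.

\item \textbf{Construction of the limit (Sections~\ref{s.limit}--\ref{s.dissipation}).} We integrate~\eqref{e.derivative} in~$\nu$ to prove that the resolvents converge. H\"older estimates give the convergence of the processes and the strict dissipation.
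\end{enumerate}

\subsection{Comparison with previous work}

Avellaneda and Majda~\cite{AM} computed scaling limits for random shear flows, for which the equation can be solved explicitly. For isotropic Gaussian flows, superdiffusive bounds were proved by Komorowski and Olla~\cite{KO} and by T\'oth and Valk\'o~\cite{TV}. In the borderline case~$\gamma=0$, the diffusivity diverges logarithmically~\cite{CHT,CMOW} and the scaling limit is Brownian~\cite{CLT}. For small~$\gamma>0$, the closest work is~\cite{ASD}, which supplies all our a priori estimates. They are restated in Proposition~\ref{p.input}, and the inequality in Theorem~\ref{t.A}(iii) is inherited from them. The evolution of coarse-grained gradients across scales, which underlies the third step above, has been studied in the borderline case by Otto and his coauthors; see~\cite{KOW} and the references there.

The persistence of randomness as~$\nu\to0$ was discovered for velocity fields which are white in time by Bernard, Gaw\k{e}dzki and Kupiainen~\cite{BGK}. In that setting the limit was constructed by Le Jan and Raimond~\cite{LR}. The relation between this randomness and dissipation, which we use in Section~\ref{s.dissipation}, is discussed in~\cite{DE}. Anomalous dissipation does not imply selection: Colombo, Crippa and Sorella~\cite{CCS} and Armstrong and Vicol~\cite{AV} constructed deterministic time-dependent flows for which different sequences of diffusivities give different limits. Their velocity fields are H\"older continuous, whereas ours is a distribution. Our argument, like that of~\cite{ASD}, requires~$\gamma$ to be small.

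\subsection{Notation}

Cubes are translates of the cubes~$\cu_n$, and~$aQ$ is the dilation of~$Q$ by the factor~$a$ about its center. We let~$\cP_n(U)$ be the family of cubes~$z+\cu_n\subseteq U$ with~$z\in3^n\Z^d$, and~$\avg$ the average over a finite family. We write~$(f)_Q\coloneqq\fint_Qf$,~$\ell_\xi(x)\coloneqq\xi\cdot x$, and~$(\nabla\cdot\h)_j\coloneqq\sum_i\partial_i\h_{ij}$ for a matrix field~$\h$. The \textbf{coarse gradient}~$\nabla_nu$ equals~$(\nabla u)_P$ on each~$P\in\cP_n(\Rd)$. For~$Q$ of side~$r$, let~$\sO_Q(u)\coloneqq r^{-1}\osc_Qu$. We often use the elementary bounds
\begin{equation*}
|(\nabla u)_Q|\leq C\sO_Q(u)\leq C\sH_Q(u)\,,\qquad s_n\leq s_{n+1}\leq3^{\gamma}s_n\,,\qquad3^{\gamma n}\leq C\gamma^{1/2}s_n\,.
\end{equation*}
The norm of~$L^q(\P)$ is~$\|\cdot\|_q$. The probability space is complete, so suprema over Borel classes of functions, such as~$\Theta(Q)$, are measurable. Unless stated otherwise, constants depend only on~$d$ and~$c_*$, and~$\gamma$ is small in terms of them. In Sections~\ref{s.cube}--\ref{s.contraction} we fix~$\nu>0$, write~$L=L_\nu$, and set
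\begin{equation*}
p\coloneqq\lceil\gamma^{-2/3}\rceil\,,\quad\ep\coloneqq\gamma^{1/21}\,,\quad k_1\coloneqq\lceil\gamma^{-1/4}\rceil\,,\quad K\coloneqq4\lceil\gamma^{-1}|\log\gamma|^{-10}\rceil\,,\quad\Lambda\coloneqq e^{p/100}\,.
\end{equation*}

\section{Estimates on a single cube}\label{s.cube}

This section recalls the results of~\cite{ASD} which we need and derives from them estimates for solutions with rough boundary values.

\subsection{The a priori estimates}

\begin{proposition}[{\cite[Theorems A, B and C]{ASD}}]\label{p.input}
If~$\gamma\leq\gamma_0(d,c_*)$, then the following statements hold for every~$\nu>0$ and every cube~$Q$ of side~$r=3^n$.
\begin{enumerate}[label=(\roman*)]
\item There is a random variable~$\cE(Q)$ such that
\begin{equation*}
\|\cE(Q)\|_q\leq C(q^{1/2}+|\log\gamma|^{1/2})\gamma^{1/2}|\log\gamma|^3\qquad\text{for }1\leq q\leq C^{-1}\gamma^{-1}|\log\gamma|^{-1}\,,
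\end{equation*}
with the following property. Let~$-Lu=-s_n\Delta v=\nabla\cdot\g$ in~$Q$ and~$u=v=h$ on~$\partial Q$, and let~$A\coloneqq[\g]_Q+\|\nabla h\|_{L^\infty(Q)}+r^{1/2}[\nabla h]_{C^{0,1/2}(Q)}$. Then
\begin{equation}\label{e.homog}
r^{-1}\|u-v\|_{L^\infty(Q)}\leq\cE(Q)A\,,\qquad\Bigl|\sG_Q(u)^2-\fint_Q|\nabla v|^2\Bigr|\leq\cE(Q)A^2\,.
\end{equation}
\item For~$\beta\in[C\gamma^{1/2},\frac12]$, there is a random positive integer~$\cX_\beta(Q)$ such that
\begin{equation}\label{e.tail}
\P[\cX_\beta(Q)\geq k]\leq C\exp\Bigl(-\frac{\beta^2(k-C)}{C\gamma}\Bigr)\,,
\end{equation}
and such that every~$u\in H^1(Q)$ satisfies
\begin{equation}\label{e.Holder}
r^{1-\beta}[u]_{C^{0,1-\beta}(\frac13Q)}\leq C3^{\beta\cX_\beta(Q)}\bigl(\|u-(u)_Q\|_{\underline L^2(Q)}+r\,\sF_Q(u)\bigr)
\end{equation}
and, for every~$k\geq\cX_\beta(Q)$ and~$x\in\frac13Q$,
\begin{equation}\label{e.Morrey}
(\nu/s_n)^{1/2}\|\nabla u\|_{\underline L^2((x+\cu_{n-k})\cap Q)}\leq C3^{\beta k}\bigl(\sG_Q(u)+\sF_Q(u)\bigr)\,.
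\end{equation}
If~$u\in H^1_0(Q)$, then~\eqref{e.Morrey} holds for every~$x\in Q$.
\item Let~$\mathsf R_\nu(t)\coloneqq((\nu t)^{2-\gamma}+c_*\gamma^{-1}t^2)^{1/(4-2\gamma)}$. For~$t>0$ and~$2\leq q\leq C^{-1}\gamma^{-1}|\log\gamma|^{-6}$,
\begin{gather}
\E\bigl[\mathbf E_0^\nu[|X_t|^q]\bigr]^{1/q}\leq Cq^{1/2}\mathsf R_\nu(t)\,,\label{e.moments}\\
\E\Bigl[\bigl|\mathbf E^\nu_0[|X_t|^2]-2d\,\mathsf R_\nu(t)^2\bigr|+\bigl|\mathbf E^\nu_0[X_t]\bigr|^2\Bigr]\leq C\gamma^{1/2}|\log\gamma|^{9/2}\,\mathsf R_\nu(t)^2\,.\label{e.variance}
\end{gather}
\end{enumerate}
\end{proposition}

In~\cite{ASD}, the bounds~\eqref{e.moments} and~\eqref{e.Holder} are displayed after Theorems~A and~C, respectively. We have made three small changes to the statements. First, we have translated the cube, using stationarity. Second, Theorem~B there uses a diffusivity which differs from~$s_n$ by a relative error~$C\gamma^{1/2}|\log\gamma|$, and we have included this error in~$\cE(Q)$. Third, Theorem~C there assumes~$C^{1,1/2}$ boundary values. These do not appear in its interior estimates, which therefore extend to all~$u\in H^1(Q)$ by approximation of the trace.

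By~\ref{J3}, the proposition also holds for~$L^*$. After taking maxima, we may assume that~$\cE(Q)$ and~$\cX_\beta(Q)$ are unchanged when all the fields change sign. Every estimate in Sections~\ref{s.cube} and~\ref{s.affine} then holds for~$L$ and~$L^*$ on the same event.

\begin{lemma}\label{l.crude}
Let~$Q'\subseteq\frac13Q$ be a cube whose side is~$3^{-k}$ times that of~$Q$. If~$k\geq\cX_\beta(Q)$, then
\begin{equation*}
\sF_{Q'}(u)\leq3^{-k/4}\sF_Q(u)\qquad\text{and}\qquad\sN_{Q'}(u)\leq C3^{2\beta k}\sN_Q(u)\,.
\end{equation*}
\end{lemma}

\begin{proof}
We have~$[\g]_{Q'}\leq3^{(\gamma-1/2)k}[\g]_Q$. The estimate~\eqref{e.Morrey} gives~$\sG_{Q'}(u)\leq C3^{(\beta+\gamma)k}\sN_Q(u)$, and~\eqref{e.Holder} gives~$\sH_{Q'}(u)\leq C3^{\beta k+\beta\cX_\beta(Q)}\sN_Q(u)$.
\end{proof}

\subsection{Good cubes}

A cube~$Q$ is \textbf{good} if~$\cE(Q)\leq\gamma^{1/7}$ and~$\cX_{1/2}(Q)\leq C_0$. Since~$\|\cE(Q)\|_p\leq C\gamma^{1/6}|\log\gamma|^3$, we can fix~$C_0$ so that
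\begin{equation}\label{e.good}
\P[Q\text{ is not good}]\leq e^{-p}\,.
\end{equation}

\begin{lemma}[Estimates on a good cube]\label{l.good}
Let~$Q$ be a good cube of side~$r=3^n$.
\begin{enumerate}[label=(\roman*)]
\item If~$h\in H^1(Q)$,~$-Lu=-s_n\Delta v=\nabla\cdot\g$ in~$Q$ and~$u=v=h$ on~$\partial Q$, then
\begin{equation*}
r^{-1}\|u-v\|_{L^\infty(Q)}\leq C\ep\bigl(\sH_Q(h)+[\g]_Q\bigr)\,.
\end{equation*}
\item Every~$u\in H^1(Q)$ satisfies~$\sN_{\frac13Q}(u)\leq C(\sO_Q(u)+\sF_Q(u))$.
\item Let~$\sN_Q(u)<\infty$, let~$v$ be the harmonic function in~$Q$ with the boundary values of~$u$, and let~$\chi\in C_c^\infty(Q)$. Then~$r^{-1}\|u-v\|_{L^\infty(Q)}\leq C(\ep\sN_Q(u)+\sF_Q(u))$ and
\begin{equation*}
\biggl|\fint_Q\chi\Bigl(\frac\nu{s_n}|\nabla u|^2-|\nabla v|^2\Bigr)\biggr|\leq Cr^2\|\nabla^2\chi\|_{L^\infty}\bigl(\ep\sN_Q(u)+\sF_Q(u)\bigr)\sN_Q(u)\,.
\end{equation*}
\end{enumerate}
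\end{lemma}

\begin{proof}
\emph{Step 1.} We prove~(i). Extend~$h$ to~$\Rd$ with the same H\"older seminorm and mollify it at scale~$\rho r$, where~$\rho\in(0,1)$. The result~$h_\rho$ satisfies
\begin{equation}\label{e.mollify}
r^{-1}\|h-h_\rho\|_{L^\infty}\leq C\rho^{1/2}\sH_Q(h)\,,\qquad\|\nabla h_\rho\|_{L^\infty}+r^{1/2}[\nabla h_\rho]_{C^{0,1/2}}\leq C\rho^{-1}\sH_Q(h)\,.
\end{equation}
By the maximum principle, replacing~$h$ by~$h_\rho$ changes~$u$ and~$v$ by at most~$\|h-h_\rho\|_{L^\infty}$. Apply~\eqref{e.homog} to the new solutions and take~$\rho=\ep^2$, so that~$\gamma^{1/7}\rho^{-1}=\ep$.

\step{2} We prove~(ii). The bound on the H\"older seminorm is~\eqref{e.Holder}. Let~$u_0$ solve~$Lu_0=0$ in~$Q$ with the boundary values of~$u$. By~\eqref{e.homog} with~$h=0$,
\begin{equation}\label{e.split}
\sG_Q(u-u_0)+r^{-1}\|u-u_0\|_{L^\infty(Q)}\leq C\sF_Q(u)\,.
\end{equation}
Subtract a constant so that~$|u|\leq\osc_Qu$, and let~$U$ solve~$LU=0$ with the boundary values of~$u^2$. For~$\psi\in H^1_0(Q)\cap L^\infty(Q)$, we test the equation for~$u_0$ with~$u_0\psi$ and the equation for~$U$ with~$\psi$. This gives
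\begin{equation}\label{e.square}
2\nu\int_Q\psi|\nabla u_0|^2=\int_Q\nabla\psi\cdot(\nu I+\kk)\nabla(U-u_0^2)=\langle-L^*\psi,U-u_0^2\rangle\,.
\end{equation}
Let~$\psi$ solve~$-L^*\psi=s_n$. Then~$\psi\geq0$, and~$\psi\geq C^{-1}r^2$ in~$\frac13Q$ by~\eqref{e.homog}. Since~$U\leq(\osc_Qu)^2$, we obtain~$\sG_{\frac13Q}(u_0)\leq C\sO_Q(u)$. With~\eqref{e.split}, this proves~(ii).

\step{3} We prove~(iii). The first bound follows from~(i) and~\eqref{e.split}. Let~$\psi\in H_0^1(Q)$ solve~$L^*\psi=s_n\Delta\chi$. By~\eqref{e.homog},~$\|\psi-\chi\|_{L^\infty}\leq C\ep r^2\|\nabla^2\chi\|_{L^\infty}$. If~$V$ is the harmonic function with the boundary values of~$u^2$, then~\eqref{e.square} and an integration by parts give
\begin{equation*}
\frac{2\nu}{s_n}\int_Q\psi|\nabla u_0|^2=\int_Q(u_0^2-U)\Delta\chi\,,\qquad2\int_Q\chi|\nabla v|^2=\int_Q(v^2-V)\Delta\chi\,.
\end{equation*}
By~(i), applied with~$h=u$ and with~$h=u^2$, we have~$|u_0^2-v^2|+|U-V|\leq C\ep r^2\sH_Q(u)^2$. Subtract the two identities, replace~$\psi$ by~$\chi$, and then replace~$u_0$ by~$u$ using~\eqref{e.split}.
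\end{proof}

\subsection{Sensitivity to smooth fields}

When another stream matrix is used in place of~$\kk$, we write it after a semicolon. For an antisymmetric field~$\h$ on a cube~$Q$ of side~$r=3^n$, let
\begin{equation*}
|\h|_Q\coloneqq s_n^{-1}\bigl(r\|\nabla\h\|_{L^\infty(Q)}+r^2\|\nabla^2\h\|_{L^\infty(Q)}\bigr)\,.
\end{equation*}
We allowed sources in the definition of~$\Theta$ in order to obtain the following multiplicative bound.

\begin{lemma}\label{l.sensitivity}
For every bounded antisymmetric field~$\kk'$ and every antisymmetric~$\h\in C^{1,1}$,
\begin{equation*}
\sF_Q(u;\kk'+\h)\leq\sF_Q(u;\kk')+C|\h|_Q\sH_Q(u)\,,\qquad\Theta(Q;\kk')\leq(1+C|\h|_{9Q})^2\,\Theta(Q;\kk'+\h)\,.
\end{equation*}
\end{lemma}

\begin{proof}
By antisymmetry,
\begin{equation}\label{e.drift}
\nabla\cdot(\h\nabla u)=\nabla\cdot\bigl((u-(u)_Q)\nabla\cdot\h\bigr)\,,\qquad\text{and}\qquad\bigl[(u-(u)_Q)\nabla\cdot\h\bigr]_Q\leq C|\h|_Q\sH_Q(u)\,.
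\end{equation}
This proves the first inequality. Hence adding~$\h$ multiplies~$\sN_{9Q}$ and~$\sN_{9Q}^*$ by at most~$1+C|\h|_{9Q}$, which proves the second.
\end{proof}

Let~$\kk_n\coloneqq\sum_{i\leq n}\jj_i$. If~$P$ has side~$3^n$, then~\ref{J2} and summation over~$i>n$ give, for every~$q\geq1$,
\begin{equation}\label{e.infrared}
\bigl\||\kk-\kk_n|_{27P}\bigr\|_q\leq C(q\gamma)^{1/2}\,.
\end{equation}
Suppose that the random variables~$Y_P$,~$P\in\cP_n(\Rd)$, have the same law, and that each depends only on the fields~$\jj_i|_{27P}$ with~$i\leq n$ and on its own independent source of randomness. By~\ref{J1}, they can be split into~$C$ families of independent variables. Symmetrization and Khintchine's inequality give, for deterministic numbers~$a_P$,
\begin{equation}\label{e.concentration}
\Bigl\|\sum_Pa_P(Y_P-\E[Y_P])\Bigr\|_p\leq Cp^{1/2}\Bigl(\sum_Pa_P^2\Bigr)^{1/2}\|Y_P\|_p\,.
\end{equation}

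\subsection{Solutions with affine boundary values}

Let~$u_\xi^Q$ and~$w_\xi^Q$ solve~$Lu=0$ and~$L^*w=0$ in~$Q$ with boundary values~$\ell_\xi$. By~\eqref{e.homog},
\begin{equation}\label{e.affine}
\sO_Q(u_\xi^Q-\ell_\xi)+\sO_Q(w_\xi^Q-\ell_\xi)\leq C\cE(Q)|\xi|\,.
\end{equation}
By Lemma~\ref{l.good}(ii), there is a constant~$C_1$ such that, if~$27Q$ is good, then
\begin{equation}\label{e.normal}
\sN_{9Q}(u_\xi^{27Q})+\sN_{9Q}^*(w_\xi^{27Q})\leq C_1|\xi|\qquad\text{for every }\xi\in\Rd\,.
\end{equation}
For~$Q$ of side~$3^n$, define a matrix~$B(Q)$ by
\begin{equation*}
\xi\cdot B(Q)\xi'\coloneqq\frac\nu{s_n}\fint_Q\nabla u^{27Q}_\xi\cdot\nabla w^{27Q}_{\xi'}
\end{equation*}
if~\eqref{e.normal} holds, and by~$B(Q)\coloneqq0$ otherwise. It depends only on the restriction of~$\kk$ to~$27Q$, modulo constants. By the definition of~$\Theta$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{e.B.Theta}
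|B(Q)|\leq C_1^2\,\Theta(Q)\leq C\,.
\end{equation}
By~\ref{J3}, the mean of~$B(\cu_n)$ commutes with all signed permutations, so it is a scalar matrix. The two sequences which we follow are defined by
\begin{equation*}
b_nI\coloneqq\E[B(\cu_n)]\qquad\text{and}\qquad\theta_n\coloneqq\|\Theta(\cu_n)\|_p\,.
\end{equation*}

\section{Affine approximation on small cubes}\label{s.affine}

Over~$K$ scales, Lemma~\ref{l.crude} loses a factor which is large when~$\gamma$ is small. We show here that there is no loss in mean square, and that solutions are nearly affine on most subcubes. The deviation from an affine function is measured by
\begin{equation*}
\sD_P(u)\coloneqq\sO_{27P}\bigl(u-\ell_{(\nabla u)_P}\bigr)\,.
\end{equation*}

\begin{proposition}\label{p.affine}
Let~$Q=\cu_m$. There is an event~$\cG_m$ of probability at least~$1-\gamma^{10}$ on which the following holds. If~$\sN_{9Q}(u)\leq1$ and~$m-K\leq n\leq m-2k_1$, then, with~$P$ ranging over~$\cP_n(Q)$,
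\begin{gather}
\max_P\sN_{27P}(u)\leq\Lambda\,,\qquad\max_P\sF_{27P}(u)\leq\ep\,,\label{e.max}\\
\avg_P\sN_{27P}(u)^2\leq C\,,\qquad\avg_P\sD_P(u)^2\leq C\ep\,,\label{e.mean}\\
\fint_Q|\nabla_nu|^2\leq\frac\nu{s_n|Q|}\int_{(1+\ep)Q}|\nabla u|^2+C\ep^{1/2}\,.\label{e.energy}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1.} We define the event. A cube~$P$ is called exceptional if one of the cubes~$3^iP$ with~$0\leq i\leq k_1$ is not good. Let~$\beta\coloneqq\gamma^{2/5}$. The event~$\cG_m$ requires that~$\cX_\beta(9Q)\leq k_1-1$ and that, for every~$n\in[m-K,m-k_1]$, the proportion of exceptional cubes in~$\cP_n(3Q)$ be at most~$e^{-p/2}$. The bound on its probability follows from~\eqref{e.tail},~\eqref{e.good} and Markov's inequality.

Since~$\beta K\leq\gamma^{-3/5}$ is much smaller than~$p$, Lemma~\ref{l.crude} gives
\begin{equation}\label{e.allcubes}
\sN_S(u)\leq\Lambda\quad\text{and}\quad\sF_S(u)\leq\ep
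\end{equation}
for every cube~$S\subseteq3Q$ of side between~$3^{m-K}$ and~$3^{m-k_1+3}$. This proves~\eqref{e.max}. It also shows that exceptional cubes contribute at most~$Ce^{-p/2}\Lambda^2\leq\ep$ to each of the averages below.

\step{2} We prove the first bound in~\eqref{e.mean}, for all~$n\in[m-K,m-k_1]$. Suppose that~$P$ is not exceptional and~$9P\subseteq3Q$, and let~$v$ be harmonic in~$9P$ with the boundary values of~$u$. Apply Lemma~\ref{l.good}(ii) in~$3P$, and Lemma~\ref{l.good}(iii) in~$9P$ with a cutoff function equal to one on~$6P$. Since~$\sO_{3P}(v)\leq C\|\nabla v\|_{\underline L^2(6P)}$, we obtain
\begin{equation*}
\sH_P(u)^2\leq C\sG_{9P}(u)^2+C\ep+C\ep\,\sH_{9P}(u)^2\leq C\sG_{9P}(u)^2+C\ep+C\ep\sum_{P'\in\cP_n(9P)}\sH_{P'}(u)^2\,.
\end{equation*}
For~$0\leq i\leq i_*\coloneqq\lfloor3^{k_1}/4\rfloor$, let~$U_i\coloneqq(1+8i\,3^{n-m})Q\subseteq3Q$ and~$A_i\coloneqq3^{-d(m-n)}\sum_{P\in\cP_n(U_i)}\sH_P(u)^2$. The cubes~$9P$ have bounded overlap and~$s_m\leq Cs_n$. Summing the last display therefore gives~$A_i\leq C+\frac12A_{i+1}$ for~$i<i_*$. Hence
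\begin{equation*}
A_4\leq C+C2^{-i_*}\Lambda^2\leq C\,.
\end{equation*}
Since~$27P\subseteq U_4$ for~$P\in\cP_n(Q)$, this bounds the average of~$\sH_{27P}(u)^2$. The average of~$\sG_{27P}(u)^2$ is at most~$C\sG_{9Q}(u)^2$.

\step{3} We prove the second bound in~\eqref{e.mean}. Choose~$i$ with~$\ep^{-1/2}\leq3^i<3\ep^{-1/2}$. Let~$P$ be a cube which is not exceptional, with center~$z$, and let~$v$ be harmonic in~$3^iP$ with the boundary values of~$u$. Lemma~\ref{l.good}(iii),~\eqref{e.allcubes} and the interior bound for~$\nabla^2v$ give
\begin{equation*}
\sO_{27P}(u-\ell_{\nabla v(z)})\leq C(3^i\ep+3^{-i})\bigl(1+\sN_{3^iP}(u)\bigr)\,.
\end{equation*}
The left side controls~$|(\nabla u)_P-\nabla v(z)|$, and hence~$\sD_P(u)$. If~$P'\in\cP_{n+i}(Q)$ contains~$P$, then~$\sN_{3^iP}(u)\leq C\sN_{27P'}(u)$. We conclude by Step~2 at scale~$n+i\leq m-k_1$.

\step{4} We prove~\eqref{e.energy}. Fix a nonnegative~$\chi\in C_c^\infty(\cu_1)$ whose integer translates sum to one. For~$P=z+\cu_n$, set
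\begin{equation}\label{e.partition}
\chi_P(x)\coloneqq\chi(3^{-n}(x-z))\,,
\end{equation}
so that~$\int\chi_P=|P|$. Let~$P$ and~$v$ be as in Step~2. By the maximum principle and the interior gradient bound,~$|\nabla v-(\nabla u)_P|\leq C\sD_P(u)$ in~$3P$. Lemma~\ref{l.good}(iii) now gives
\begin{equation*}
|(\nabla u)_P|^2\leq\frac\nu{s_n|P|}\int\chi_P|\nabla u|^2+C\sD_P(u)\sN_{27P}(u)+C\ep\bigl(1+\sN_{27P}(u)^2\bigr)\,.
\end{equation*}
Average over~$P$ and use~\eqref{e.mean}.
\end{proof}

\section{Averaging with relative errors}\label{s.average}

The goal of this section is to bound~$\theta_m$ by the numbers~$b_n$ at smaller scales. No additive error is allowed, since both sequences will tend to zero.

\subsection{Reduction to the coarse gradients}

\begin{proposition}\label{p.average}
Let~$Q=\cu_m$ and~$\frac14K\leq m-n\leq K$. With probability at least~$1-\gamma^4$, the event~$\cG_m$ holds and, for all~$u$ and~$w$ with~$\sN_{9Q}(u)\leq1$ and~$\sN^*_{9Q}(w)\leq1$,
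\begin{equation}\label{e.average}
\biggl|\frac\nu{s_n}\fint_Q\nabla u\cdot\nabla w-b_n\fint_Q\nabla_nu\cdot\nabla_nw\biggr|\leq\ep^{1/3}\theta_n\,.
\end{equation}
\end{proposition}

\begin{proof}
Step~1 decouples the subcubes, Step~2 replaces~$u$ and~$w$ on each of them by solutions with affine boundary values, and Step~3 averages the resulting matrices over blocks on which the slopes are nearly constant.

\step{1} For each~$P\in\cP_n(Q)$, let~$\kk^P$ be obtained from~$\kk$ by replacing~$(\jj_i)_{i>n}$ with an independent copy, using different copies for different cubes. Each~$\kk^P$ has the law of~$\kk$, and~\eqref{e.concentration} applies to the matrices~$B^P\coloneqq B(P;\kk^P)$. The assertion of the proposition does not involve these copies, so we may prove it on the enlarged probability space.

Call~$P$ regular if~$27P$ is good for~$\kk^P$ and~$|\kk-\kk^P|_{27P}\leq\ep$. By~\eqref{e.good} and~\eqref{e.infrared} with~$q=p$, this fails with probability at most~$2e^{-p}$. Let~$k_0\coloneqq\lceil2\log_3\gamma^{-1}\rceil$. For~$P\in\cP_n(Q)$ and~$S\in\cP_{n+k_0}(Q)$, set
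\begin{equation*}
Y_P\coloneqq\Theta(P)+\Theta(P;\kk^P)+\theta_n\,,\qquad Y'_S\coloneqq\Bigl|\avg_{P\in\cP_n(S)}B^P-b_nI\Bigr|\,.
\end{equation*}
We have~$\|Y_P\|_p\leq3\theta_n$. By~\eqref{e.concentration} and~\eqref{e.B.Theta},~$\|Y'_S\|_p\leq Cp^{1/2}3^{-k_0}\theta_n\leq\gamma\theta_n$. By Markov's inequality, with probability at least~$1-\gamma^4$, the event~$\cG_m$ holds, the proportion of irregular cubes is at most~$e^{-p/2}$, and
\begin{equation*}
\bigl(\avg_PY_P^p\bigr)^{1/p}\leq9\theta_n\,,\qquad\bigl(\avg_S(Y_S')^p\bigr)^{1/p}\leq3\gamma\theta_n\,.
\end{equation*}
We work on this event. If~$0\leq\omega_P\leq C\Lambda^2$ and~$\avg_P\omega_P\leq a$, where~$a\geq\gamma$, then H\"older's inequality gives
\begin{equation}\label{e.weights}
\avg_PY_P\omega_P\leq9\theta_n(C\Lambda^2)^{1/p}a^{1-1/p}\leq Ca\theta_n\,.
\end{equation}
The same bound holds for~$Y'_S$, with an additional factor~$\gamma$.

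\step{2} Let~$\xi_P\coloneqq(\nabla u)_P$,~$\xi'_P\coloneqq(\nabla w)_P$ and~$N_P\coloneqq1+\sN_{27P}(u)+\sN_{27P}^*(w)$. Let~$u^P$ and~$w^P$ be the solution and the adjoint solution for~$\kk^P$ in~$27P$ with boundary values~$\ell_{\xi_P}$ and~$\ell_{\xi_P'}$. If~$P$ is regular, then~\eqref{e.affine}, Lemma~\ref{l.sensitivity} and~\eqref{e.max} give
\begin{equation*}
\sO_{27P}(u-u^P)+\sF_{27P}(u-u^P;\kk^P)\leq\sD_P(u)+C\ep N_P\,.
\end{equation*}
By Lemma~\ref{l.good}(ii), the right side also controls~$\sN_{9P}(u-u^P;\kk^P)$. The same holds for~$w-w^P$. Moreover,~$\sN_{9P}(u^P;\kk^P)+\sN_{9P}^*(w;\kk^P)\leq CN_P$. We write
\begin{equation*}
\nabla u\cdot\nabla w-\nabla u^P\cdot\nabla w^P=\nabla(u-u^P)\cdot\nabla w+\nabla u^P\cdot\nabla(w-w^P)
\end{equation*}
and apply the definition of~$\Theta(P;\kk^P)$ to each term. This yields
\begin{equation*}
\biggl|\frac\nu{s_n}\fint_P\nabla u\cdot\nabla w-\xi_P\cdot B^P\xi_P'\biggr|\leq Y_P\omega_P\,,\qquad\omega_P\coloneqq CN_P\bigl(\sD_P(u)+\sD_P(w)+\ep N_P\bigr)\,.
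\end{equation*}
If~$P$ is irregular, then the inequality holds with~$\omega_P\coloneqq C\Lambda^2$, by~\eqref{e.max} and~\eqref{e.B.Theta}. By~\eqref{e.mean}, we have~$\avg_P\omega_P\leq C\ep^{1/2}$. Hence~\eqref{e.weights} gives
\begin{equation}\label{e.step2}
\biggl|\frac\nu{s_n}\fint_Q\nabla u\cdot\nabla w-\avg_P\xi_P\cdot B^P\xi'_P\biggr|\leq C\ep^{1/2}\theta_n\,.
\end{equation}

\step{3} If~$P\subseteq P'$ are triadic cubes of consecutive scales, then~$|(\nabla u)_P-(\nabla u)_{P'}|\leq C\sD_{P'}(u)$. Summing~\eqref{e.mean} over~$k_0$ scales, we obtain
\begin{equation*}
\|\nabla_nu-\nabla_{n+k_0}u\|_{\underline L^2(Q)}\leq Ck_0\ep^{1/2}\,,
\end{equation*}
and likewise for~$w$. In~$\avg_P\xi_P\cdot(B^P-b_nI)\xi_P'$, replace~$\xi_P$ and~$\xi_P'$ by~$(\nabla u)_S$ and~$(\nabla w)_S$, where~$S\in\cP_{n+k_0}(Q)$ contains~$P$. Since~$|B^P-b_nI|\leq CY_P$, the error is at most~$Ck_0\ep^{1/2}\theta_n$, by~\eqref{e.weights}. The new average is bounded in absolute value by
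\begin{equation*}
\avg_SY_S'\,|(\nabla u)_S|\,|(\nabla w)_S|\leq C\gamma\theta_n\,.
\end{equation*}
Together with~\eqref{e.step2}, this proves~\eqref{e.average}, because~$Ck_0\ep^{1/2}\leq\ep^{1/3}$.
\end{proof}

\subsection{Recovering the high moment}

Proposition~\ref{p.average} uses the~$p$th moment of~$\Theta$ and controls only a lower one. The next lemma compensates for this loss. For a bounded sequence~$(a_m)_{m\in\Z}$, we write
\begin{equation*}
a_m^*\coloneqq\sup_{k\geq0}3^{-3\gamma k}|a_{m-k}|\,.
\end{equation*}

\begin{lemma}\label{l.reverse}
For every~$m\in\Z$, we have~$\theta_m\leq C\,\E[\Theta(\cu_{m-k_1})]+\gamma\theta_m^*$.
\end{lemma}

\begin{proof}
Let~$\beta\coloneqq\gamma^{1/4}$ and~$\cX\coloneqq\max\{\cX_\beta(9\cu_m),k_1\}$. Fix~$k\geq k_1$ and let~$n\coloneqq m-k$. On the event~$\{\cX=k\}$, Lemmas~\ref{l.crude} and~\ref{l.sensitivity} give
\begin{equation*}
\Theta(\cu_m)\leq C3^{4\beta k}\avg_{P\in\cP_n(\cu_m)}\Theta(P)\leq C3^{4\beta k}\avg_{P\in\cP_n(\cu_m)}a_P\,\Theta(P;\kk_n)\,,
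\end{equation*}
where~$a_P\coloneqq(1+C|\kk-\kk_n|_{9P})^2$. The variables~$a_P$ are independent of~$\kk_n$, and~$\|a_P\|_{2p}\leq C$ by~\eqref{e.infrared}. Lemma~\ref{l.sensitivity} also gives~$\Theta(P;\kk_n)\leq a_P\Theta(P)$. Restricting to the independent event~$\{a_P\leq2\E[a_P]\}$, we find that~$\|\Theta(P;\kk_n)\|_q\leq C\|\Theta(P)\|_q$ for every~$q\geq1$.

We apply~\eqref{e.concentration} conditionally on~$(a_P)$, and obtain
\begin{equation*}
\avg_Pa_P\Theta(P;\kk_n)\leq C\,\E[\Theta(\cu_n)]\avg_Pa_P+R_k\,,\qquad\text{with}\quad\|R_k\|_p\leq Cp^{1/2}3^{-k}\theta_n\,.
\end{equation*}
Summing over the values of~$\cX$ gives
\begin{equation*}
\theta_m\leq C\sum_{k\geq k_1}3^{4\beta k}\Bigl(\P[\cX=k]^{1/(2p)}\,\E[\Theta(\cu_{m-k})]+p^{1/2}3^{-k}\theta_{m-k}\Bigr)\,.
\end{equation*}
We have~$3^{4\beta k_1}\leq C$. For~$k>k_1$, the bound~\eqref{e.tail} gives~$\P[\cX=k]^{1/(2p)}\leq C\exp(-\gamma^{1/6}k/C)$. Finally,~$\theta_{m-k}\leq3^{3\gamma k}\theta_m^*$. Since~$\beta$ and~$\gamma$ are much smaller than~$\gamma^{1/6}$, and~$\gamma^{1/6}k_1\geq\gamma^{-1/12}$, all the terms other than~$C\,\E[\Theta(\cu_{m-k_1})]$ add up to at most~$\gamma\theta_m^*$.
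\end{proof}

\begin{corollary}\label{c.theta}
For every~$m\in\Z$, we have~$\theta_m^*\leq Cb_{m-K}^*$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{p.average} with~$n=m-K$, using~\eqref{e.mean} on its event and the Cauchy--Schwarz inequality on the complement. This gives
\begin{equation*}
\E[\Theta(\cu_m)]\leq C|b_{m-K}|+\ep^{1/3}\theta_{m-K}+\gamma^2\theta_m\,.
\end{equation*}
Since~$\gamma(K+k_1)\leq1$, Lemma~\ref{l.reverse} yields~$\theta_m\leq Cb^*_{m-K}+C\ep^{1/3}\theta_m^*$. Apply this at scale~$m-k$, multiply by~$3^{-3\gamma k}$, and take the supremum over~$k\geq0$. We obtain~$\theta^*_m\leq Cb^*_{m-K}+C\ep^{1/3}\theta_m^*$. The last term is finite by~\eqref{e.B.Theta} and can be absorbed.
\end{proof}

\section{The contraction step}\label{s.contraction}

We now derive a closed recursion for~$(b_m)$, compute its coefficient to leading order, and prove Theorem~\ref{t.C}.

\subsection{The recursion}

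Fix a unit vector~$e$. Let~$Q\coloneqq\cu_m$,~$u\coloneqq u_e^{27Q}$ and~$w\coloneqq w_e^{27Q}$. Let~$\cA$ be the event that~$\cG_m$ holds and that~$9Q$ and~$27Q$ are good. For~$\frac14K\leq k\leq K$, define
\begin{equation*}
\rho_{m,k}\coloneqq\frac{s_{m-k}}{s_m}\,\E\Bigl[\indc_\cA\fint_Q\nabla_{m-k}u\cdot\nabla_{m-k}w\Bigr]\,.
\end{equation*}

\begin{lemma}\label{l.recursion}
Let~$\frac14K\leq k\leq K$. Then
\begin{equation}\label{e.recursion}
|b_m-\rho_{m,k}\,b_{m-k}|\leq C\ep^{1/3}b^*_{m-K}\,.
\end{equation}
Moreover, on~$\cA$, the following bounds hold for~$u$ and for~$w$:
\begin{equation}\label{e.coarse.energy}
\fint_Q|\nabla_{m-k}u|^2\leq3^{\gamma k}+C\ep^{1/3}\,,\qquad|(\nabla u)_Q-e|\leq C\ep\,.
\end{equation}
\end{lemma}

\begin{proof}
On~$\cA$ we have~\eqref{e.normal}. On the intersection of~$\cA$ with the event of Proposition~\ref{p.average}, we evaluate~$e\cdot B(Q)e$ by~\eqref{e.average}. On the complement, which has probability at most~$2\gamma^4$, we use~\eqref{e.B.Theta} and~\eqref{e.mean}. This bounds the left side of~\eqref{e.recursion} by~$C\ep^{1/3}(\theta_{m-k}+\theta_m)$, and Corollary~\ref{c.theta} gives~\eqref{e.recursion}.

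The second bound in~\eqref{e.coarse.energy} follows from~\eqref{e.affine}. For the same reason, the harmonic function~$v$ in~$9Q$ with the boundary values of~$u$ satisfies~$|\nabla v-e|\leq C\ep$ in~$3Q$. Apply Lemma~\ref{l.good}(iii) in~$9Q$, with a cutoff function which equals one on~$(1+\ep^{1/3})Q$ and vanishes outside~$(1+2\ep^{1/3})Q$. We obtain
\begin{equation*}
\frac\nu{|Q|}\int_{(1+\ep)Q}|\nabla u|^2\leq(1+C\ep^{1/3})\,s_{m+2}\,.
\end{equation*}
The first bound now follows from~\eqref{e.energy}.
\end{proof}

\subsection{The contraction factor}

In the rest of this section we fix~$\eta\in(0,\frac1{100}]$. The constants and the smallness of~$\gamma$ may now depend on~$\eta$. Set
\begin{equation*}
\delta\coloneqq\gamma^{1/2}|\log\gamma|^4\,.
\end{equation*}
Proposition~\ref{p.input}(i) with~$q=20|\log\gamma|$ gives~$\P[\cE(S)>\delta]\leq\gamma^{20}$ and~$\|\cE(S)\|_8\leq\delta$ for every cube~$S$. A single field changes a coarse gradient by an amount of order~$\gamma^{1/2}$. To detect this change, we first remove almost all of the loss caused by mollification in Lemma~\ref{l.good}.

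\begin{lemma}\label{l.sharp}
Let~$P$ be a cube and~$S\coloneqq3^{101}P$. There is a random variable~$\mathcal D_P$, with~$\|\mathcal D_P\|_8\leq C\gamma^{-1/100}\delta$, such that, for every bounded solution of~$Lf=0$ in~$S$, there is a harmonic function~$v$ in~$3P$ satisfying
\begin{equation*}
\|f-v\|_{L^\infty(3P)}\leq\mathcal D_P\osc_Sf\,.
\end{equation*}
\end{lemma}

\begin{proof}
The inequality always holds with~$\mathcal D_P=1$. It therefore suffices to work on the event, of probability at least~$1-C\gamma^{20}$, that the cubes~$3^tP$ with~$1\leq t\leq101$ are good and satisfy~$\cE(3^tP)\leq\delta$. Let~$\rho\coloneqq\gamma^{1/100}$ and~$f_{101}\coloneqq f$.

Given a solution~$f_{t+1}$ in~$3^{t+1}P$, we bound its H\"older seminorm in~$3^tP$ by Lemma~\ref{l.good}(ii) and mollify it as in~\eqref{e.mollify}. Let~$g_t$ be the solution in~$3^tP$ with the mollified boundary values, and let~$f_t\coloneqq f_{t+1}-g_t$. Then~$|f_t|\leq C\rho^{1/2}\osc f_{t+1}$. By~\eqref{e.homog}, the function~$g_t$ is within~$C\delta\rho^{-1}\osc f_{t+1}$ of a harmonic function. In~$3P$ we have~$f=f_1+g_1+\dots+g_{100}$, and~$|f_1|\leq C\gamma^{1/2}\osc_Sf$.
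\end{proof}

\begin{proposition}\label{p.contraction}
For every~$m\in\Z$ and~$\frac14K\leq k\leq K$, we have~$\rho_{m,k}\geq3^{-(2+\eta)\gamma k}$. If
\begin{equation}\label{e.turbulent}
\nu^2\leq\eta\,c_*\gamma^{-1}3^{2\gamma(m-K)}\,,
\end{equation}
then~$\rho_{m,K}\leq3^{-(2-19\eta)\gamma K}$.
\end{proposition}

\begin{proof}
Let~$\kappa\coloneqq\gamma K\log3$. This number is comparable to~$|\log\gamma|^{-10}$, so~$\kappa^2$ and all positive powers of~$\gamma$ are negligible compared with~$\kappa$.

For the lower bound, use the identity~$2\xi\cdot\xi'=|\xi+\xi'|^2-|\xi|^2-|\xi'|^2$. Jensen's inequality and~\eqref{e.coarse.energy} show that, on~$\cA$, the mean of~$\nabla_{m-k}u\cdot\nabla_{m-k}w$ over~$Q$ is at least~$2-3^{\gamma k}-C\ep^{1/3}$. Since~$s_{m-k}/s_m\geq3^{-\gamma k}$, the lower bound follows.

Now assume~\eqref{e.turbulent} and let~$n\coloneqq m-K$. We bound~$\nabla_nu-\nabla_nw$ from below by testing it against a sum of linearized correctors. Step~1 constructs these correctors, Step~2 computes the effect of one field on a local solution, Step~3 transfers the result to~$u$, and Step~4 sums over the fields.

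\step{1} We construct the test functions. Let~$\zeta$ be a smooth radial probability density with compact support, and let~$\zeta_a\coloneqq a^{-d}\zeta(\cdot/a)$. By Newton's theorem, there is~$\Gamma\in C_c^\infty(\Rd)$ with~$-\Delta\Gamma=\zeta_a-\zeta_{1/a}$. Define the stationary fields
\begin{equation*}
\phi_j\coloneqq3^{(2-d)j}\,\Gamma(3^{-j}\,\cdot)*\nabla\cdot(\jj_je)\,.
\end{equation*}
The spectral measure of~$\nabla\Delta^{-1}\nabla\cdot(\jj_0e)$ has mass~$c_*\log3$, by~\ref{J4}. It is dominated by the spectral measure of~$\jj_0e$, which has a bounded density and a bounded second moment, by~\ref{J1} and~\ref{J2}. The Fourier transform of~$\zeta_a-\zeta_{1/a}$ is bounded and tends to one locally uniformly away from the origin as~$a\to0$. We can therefore fix~$a(\eta,d,c_*)>0$ so that
\begin{equation}\label{e.corrector}
\E[\phi_j\,\nabla\cdot(\jj_je)]\geq(1-\eta)\,3^{2\gamma j}c_*\log3\,,\qquad\E[|\nabla\phi_j|^2]\leq(1+\eta)\,3^{2\gamma j}c_*\log3\,.
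\end{equation}

Let~$J\coloneqq\Z\cap[n+k_1,m-3k_1]$. Fix~$j\in J$, and let~$P$ range over the cubes of~$\cP_j(Q)$ with~$3P\subseteq Q$. With~$\chi_P$ as in~\eqref{e.partition}, set
\begin{equation*}
\varphi_P\coloneqq\chi_P\phi_j\,,\qquad\sigma_P\coloneqq3^{(1-\gamma)j}\|\nabla^2\varphi_P\|_{L^\infty}\,,\qquad I_P(f)\coloneqq\frac{3^{-\gamma j}}{|P|}\int\nabla f\cdot\nabla\varphi_P\,.
\end{equation*}
By~\ref{J2}, we have~$\|\sigma_P\|_8\leq C$. Integration by parts gives, for every harmonic function~$v$ in~$3P$,
\begin{equation}\label{e.I}
|I_P(f)|\leq C\sigma_P3^{-j}\|f-v\|_{L^\infty(3P)}\,.
\end{equation}

\step{2} With~$S\coloneqq3^{101}P$, we show that
\begin{equation}\label{e.response}
\bigl|\E[I_P(u_e^S)]-3^{-\gamma j}s_{j+2}^{-1}\,\E[\phi_j\nabla\cdot(\jj_je)]\bigr|\leq C\ep\delta\,.
\end{equation}
Let~$\tilde\kk$ be obtained by reversing the sign of~$\jj_j$ alone, let~$\tilde u$ be the solution for~$\tilde\kk$ in~$S$ with boundary values~$\ell_e$, and let~$z\coloneqq u_e^S-\tilde u$. The reversal preserves the law of the fields and changes the sign of~$\varphi_P$. Hence
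\begin{equation*}
\E[I_P(u_e^S)]=\tfrac12\,\E[I_P(z)]\,.
\end{equation*}
By~\eqref{e.drift}, we have~$-Lz=\nabla\cdot\g$, where~$\g\coloneqq2(\tilde u-(\tilde u)_{27P})\nabla\cdot\jj_j$.

Consider the event that~$9P$ and~$27P$ are good for~$\kk$, that~$81P$ is good for~$\tilde\kk$, and that~$\cE(S)$,~$\cE(S;\tilde\kk)$ and~$|\jj_j|_{27P}$ are at most~$\delta$. Its probability is at least~$1-C\gamma^{20}$. On this event,~\eqref{e.affine} and Lemma~\ref{l.good}(ii) give~$\sH_{27P}(\tilde u)\leq C$, and so~$[\g]_{27P}\leq C\delta$. They also give~$\sO_{27P}(z)\leq C\delta$, and then~$\sH_{9P}(z)\leq C\delta$. By Lemma~\ref{l.good}(i), the function~$z$ is within~$C\ep\delta3^j$ of a solution of~$-s_{j+2}\Delta\bar z=\nabla\cdot\g$ in~$9P$. Therefore, by~\eqref{e.I},
\begin{equation*}
\biggl|I_P(z)+\frac{3^{-\gamma j}}{s_{j+2}|P|}\int\g\cdot\nabla\varphi_P\biggr|\leq C\sigma_P\ep\delta\,.
\end{equation*}
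Replacing~$\tilde u$ by~$\ell_e$ in~$\g$ causes a further error of at most~$C\sigma_P\delta^2$. Since~$\nabla\cdot\jj_j$ is divergence free, the integral then becomes~$-2\int\chi_P\phi_j\nabla\cdot(\jj_je)$. We take expectations. By~\eqref{e.I} and~\eqref{e.affine}, the complementary event contributes at most~$C\gamma^{10}$. This proves~\eqref{e.response}.

\step{3} We replace~$u_e^S$ by~$u$. Let~$P'\in\cP_{j+101}(Q)$ contain~$P$, so that~$S\subseteq3P'$, and let~$\xi\coloneqq(\nabla u)_{P'}$. In~$S$ we decompose
\begin{equation*}
u=u_e^S+u_{\xi-e}^S+f\,,\qquad Lf=0\,,\qquad\sO_S(f)\leq C\sD_{P'}(u)+C\cE(S)|\xi|\,.
\end{equation*}
By~\eqref{e.I},~\eqref{e.affine} and Lemma~\ref{l.sharp},
\begin{equation*}
|I_P(u)-I_P(u_e^S)|\leq C\sigma_P\Bigl(\cE(S)|\xi-e|+\mathcal D_P\bigl(\sD_{P'}(u)+\cE(S)|\xi|\bigr)\Bigr)\,.
\end{equation*}
On~$\cA$, the average of~$|\xi-e|^2$ over~$P$ is at most~$C\kappa$, by~\eqref{e.coarse.energy} and Jensen's inequality. The average of~$\sD_{P'}(u)^2$ is at most~$C\ep$, by~\eqref{e.mean}. H\"older's inequality yields
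\begin{equation}\label{e.transfer}
\E\Bigl[\indc_\cA\avg_P|I_P(u)-I_P(u_e^S)|\Bigr]\leq C\delta\bigl(\kappa^{1/2}+\gamma^{-1/100}\ep^{1/2}\bigr)\leq C\gamma^{1/2}|\log\gamma|^{-1}\,.
\end{equation}
We may also replace~$\nabla u$ by~$\nabla_nu$ in~$I_P(u)$. Indeed, on each~$R\in\cP_n(3P)$, integration by parts gives
\begin{equation*}
\biggl|\fint_R\nabla u\cdot\bigl(\nabla\varphi_P-(\nabla\varphi_P)_R\bigr)\biggr|\leq C3^n\|\nabla^2\varphi_P\|_{L^\infty}\sO_R(u)\,.
\end{equation*}
By~\eqref{e.mean}, this replacement adds at most~$C3^{n-j}\leq\gamma$ to the right side of~\eqref{e.transfer}.

\step{4} We sum over the fields. Let
\begin{equation*}
\Phi\coloneqq\sum_{j\in J}\sum_P\varphi_P\qquad\text{and}\qquad V\coloneqq c_*\log3\sum_{j\in J}3^{2\gamma j}\,.
\end{equation*}
By~\eqref{e.turbulent}, we have~$c_*3^{2\gamma n}\geq(1-\eta)\gamma s_n^2$. Consequently,
\begin{equation}\label{e.V}
V\geq(1-2\eta)\kappa s_n^2\,,\qquad s_n/s_m\leq1-(1-2\eta)\kappa\,,
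\end{equation}
and the main term in~\eqref{e.response} is at least~$C^{-1}\gamma^{1/2}$. The errors in~\eqref{e.response} and~\eqref{e.transfer} are negligible compared with it, as is the cost of inserting~$\indc_\cA$ in~\eqref{e.response}. For each~$j$, the sum of the functions~$\chi_P$ equals one outside a part of~$Q$ of relative volume at most~$C3^{-k_1}$. Using~\eqref{e.corrector} and the independence of the centered fields~$\phi_j$, we obtain
\begin{equation*}
\E\Bigl[\indc_\cA\fint_Q\nabla_nu\cdot\nabla\Phi\Bigr]\geq(1-2\eta)\frac V{s_n}\,,\qquad\E\Bigl[\fint_Q|\nabla\Phi|^2\Bigr]\leq(1+2\eta)V\,.
\end{equation*}
Reversing the signs of all the fields preserves~$\cA$, exchanges~$u$ and~$w$, and changes the sign of~$\Phi$. The first inequality therefore also holds with~$-\nabla_nw$ in place of~$\nabla_nu$. By the Cauchy--Schwarz inequality and~\eqref{e.V},
\begin{equation*}
\E\Bigl[\indc_\cA\fint_Q|\nabla_nu-\nabla_nw|^2\Bigr]\geq\frac{4(1-2\eta)^2}{1+2\eta}\,\frac V{s_n^2}\geq4(1-8\eta)\kappa\,.
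\end{equation*}
The identity~$2\xi\cdot\xi'=|\xi|^2+|\xi'|^2-|\xi-\xi'|^2$ and~\eqref{e.coarse.energy} now give
\begin{equation*}
\E\Bigl[\indc_\cA\fint_Q\nabla_nu\cdot\nabla_nw\Bigr]\leq e^\kappa+C\ep^{1/3}-2(1-8\eta)\kappa\leq1-(1-17\eta)\kappa\,.
\end{equation*}
With the second bound in~\eqref{e.V}, we conclude that~$\rho_{m,K}\leq\exp(-(2-19\eta)\kappa)$.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Theorem~\ref{t.C}]
It suffices to prove the theorem with~$20\eta$ in place of~$\eta$.

\step{1} We prove the upper bound. Let~$m_0$ be the least~$m$ satisfying~\eqref{e.turbulent}, and let~$\alpha\coloneqq(2-20\eta)\gamma$. By~\eqref{e.B.Theta}, there is a constant~$A$ with~$|b_m|\leq A$ for all~$m$. We claim that
\begin{equation*}
|b_m|\leq A3^{-\alpha(m-m_0)}\qquad\text{for every }m\in\Z\,.
\end{equation*}
This is clear for~$m\leq m_0$. If~$m>m_0$ and the claim holds at all smaller scales, then~$b^*_{m-K}\leq A3^{-\alpha(m-K-m_0)}$, since~$\alpha\leq3\gamma$. By~\eqref{e.recursion} and Proposition~\ref{p.contraction},
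\begin{equation*}
|b_m|\leq\bigl(3^{-(2-19\eta)\gamma K}+C\ep^{1/3}\bigr)b_{m-K}^*\leq3^{-\alpha K}b^*_{m-K}\,,
\end{equation*}
which proves the claim. For~$m\geq m_0$ we have~$3^{-\gamma(m-m_0)}\leq C\nu/s_m$, and Corollary~\ref{c.theta} gives~$\theta_m\leq C(\nu/s_m)^{2-20\eta}$. For~$m<m_0$ we have~$s_m\leq C\nu$, and the same bound follows from~\eqref{e.B.Theta}.

\step{2} We prove the lower bound. Testing the equation for~$u$ with~$u-\ell_e$ gives
\begin{equation*}
\nu^2\,\E\bigl[\|\nabla u-e\|_{\underline L^2(27Q)}^2\bigr]\leq\E\bigl[\|\kk-(\kk)_{27Q}\|^2_{\underline L^2(27Q)}\bigr]\leq C\gamma^{-1}3^{2\gamma m}\,,
\end{equation*}
and likewise for~$w$. Let~$m_1$ be the largest integer with~$C_2\gamma^{-1}3^{2\gamma m_1}\leq\nu^2$. If the constant~$C_2$ is large enough, then~$\frac12\leq b_m\leq A$ for all~$m\leq m_1$. We claim that
\begin{equation}\label{e.lower}
b_m\geq3^{-(2+2\eta)\gamma k}\,b_{m-k}\qquad\text{for all }m>m_1\text{ and }\tfrac14K\leq k\leq\tfrac12K\,.
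\end{equation}
Suppose that this holds at all scales below~$m$. Then~$b_j>0$ for~$j<m$, and
\begin{equation*}
b_i\leq2A\,3^{3\gamma(j-i)}b_j\qquad\text{whenever }i+\tfrac14K\leq j<m\,.
\end{equation*}
To see this, write~$j-i$ as a sum of integers in~$[\frac14K,\frac12K]$, and apply~\eqref{e.lower} repeatedly, starting from~$j$, until the scale equals~$i$ or is at most~$m_1$. It follows that~$b^*_{m-K}\leq Cb_{m-k}$. By~\eqref{e.recursion}, we obtain~$b_m\geq(\rho_{m,k}-C\ep^{1/3})b_{m-k}$, and Proposition~\ref{p.contraction} gives~\eqref{e.lower} at scale~$m$.

For~$m>m_1$ we have~$3^{\gamma(m-m_1)}\leq Cs_m/\nu$. Iterating~\eqref{e.lower} therefore gives~$b_m\geq C^{-1}(\nu/s_m)^{2+2\eta}$ for every~$m$. We conclude by~\eqref{e.B.Theta}.
\end{proof}

\section{Convergence of the process}\label{s.limit}

This section deduces Theorem~\ref{t.A} from Theorem~\ref{t.C} with~$\eta=1$. We take~$\nu\in(0,1]$ and~$q\coloneqq100d^2$. Multiplicative constants may now depend on~$\gamma$, on the data and on the resolvent parameter, but not on~$\nu$. Constants in exponents depend only on~$d$.

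For~$\lambda>0$ and an integer~$M\geq0$, let~$R^{\nu,M}_\lambda f\in H_0^1(\cu_M)$ be the solution of~$\lambda u-L_\nu u=f$. This is the resolvent of~$X$ killed at its exit time~$\tau_M$ from~$\cu_M$. For~$f\geq0$, it increases as~$M\to\infty$ to the resolvent~$R^\nu_\lambda f$ of~$X$. The dual process with respect to Lebesgue measure has generator~$L_\nu^*$ and the same annealed law.

We use two consequences of Proposition~\ref{p.input}. Since Lebesgue measure is invariant and the flow is stationary, the increments of~$X$ are stationary under the annealed law. Thus~\eqref{e.moments} gives
\begin{equation}\label{e.increments}
\E\bigl[\mathbf E_x^\nu[|X_{t+h}-X_t|^q]\bigr]^{1/q}\leq C\,\mathsf R_\nu(h)\leq C(h^{1/2}+h)\,.
\end{equation}
Next, a bounded function~$f$ on a cube of side~$r$ is the divergence of a field with~$C^{0,1/2}$ seminorm at most~$Cr^{1/2}\|f\|_{L^\infty}$. Since~$s_n\geq3^{\gamma n}$, the estimate~\eqref{e.Holder} gives, for every cube~$P$ of side~$r\leq9$,
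\begin{equation}\label{e.M}
r^{1/2}[u]_{C^{0,1/2}(P)}\leq\cM_\nu(P)\bigl(\|u-(u)_{3P}\|_{\underline L^2(3P)}+r^{3/2}\|L_\nu u\|_{L^\infty(3P)}\bigr)\,,
\end{equation}
where~$\cM_\nu(P)\geq1$ and~$\|\cM_\nu(P)\|_q\leq C$.

\subsection{Convergence of the resolvents}

\begin{lemma}\label{l.Dirichlet}
There is~$c(d)>0$ such that, for every~$M\geq0$,
\begin{equation*}
\E\bigl[\nu\,\|\partial_\nu R_\lambda^{\nu,M}\|_{L^\infty\to L^1}\bigr]\leq C3^{CM}\nu^c\,.
\end{equation*}
\end{lemma}

\begin{proof}
Let~$|f|,|g|\leq1$, let~$u\coloneqq R_\lambda^{\nu,M}f$, and let~$w$ solve the adjoint problem with source~$g$. As in~\eqref{e.derivative}, we have~$\partial_\nu\int gu=-\int\nabla u\cdot\nabla w$. The maximum principle and the energy identity give~$|u|\leq\lambda^{-1}$,~$|L_\nu u|\leq2$ and~$\nu\int|\nabla u|^2\leq\lambda^{-1}3^{dM}$, and the analogous bounds for~$w$. Partition~$\cu_M$ into triadic cubes~$P$ of side~$r\leq1$.

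If~$27P\subseteq\cu_M$, then~\eqref{e.M} bounds~$\sN_{9P}(u)$ and~$\sN^*_{9P}(w)$ by~$C(3^M/r)^C\cM_\nu(9P)$. These cubes contribute at most
\begin{equation*}
C(3^M/r)^C\sum_P\cM_\nu(9P)^2\,\Theta(P)
\end{equation*}
to~$\nu|\int\nabla u\cdot\nabla w|$. By Theorem~\ref{t.C}, the expectation of this quantity is at most~$C(3^M/r)^C\nu$.

The remaining cubes have total volume at most~$C3^{dM}r$. On each of them,~\eqref{e.Morrey} with~$\beta=\frac14$ gives
\begin{equation*}
\nu\fint_P\bigl(|\nabla u|^2+|\nabla w|^2\bigr)\leq C3^{CM}3^{d\cX_{1/4}(\cu_M)}r^{-1/2}\,.
\end{equation*}
The random factor covers the case in which~\eqref{e.Morrey} does not apply at this depth, and it has bounded expectation. Neither bound depends on~$f$ or~$g$. The expectation in the lemma is therefore at most~$C3^{CM}(r^{-C}\nu+r^{1/2})$, and we choose~$r$ comparable to a small power of~$\nu$.
\end{proof}

\begin{proposition}\label{p.resolvent}
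Let~$\lambda>0$ and~$f\in C_c(\Rd)$. There is a random function~$R^0_\lambda f$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Almost surely,~$R^\nu_\lambda f\to R^0_\lambda f$ in~$L^1(\Rd)$ as~$\nu\to0$, and~$\lambda\int R_\lambda^0f=\int f$.
\item For each~$\nu\in[0,1]$, the function~$R_\lambda^\nu f$ belongs to~$C_0(\Rd)$ almost surely, and
\begin{equation*}
\E\bigl[\|R^\nu_\lambda f-R^0_\lambda f\|_{L^\infty(\Rd)}\bigr]\leq C\nu^c\,.
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that~$f\geq0$.

\step{1} We prove~(i). By Lemma~\ref{l.Dirichlet}, the derivative of~$R_\lambda^{\nu,M}$ is almost surely integrable over~$\nu\in(0,1)$. Hence~$R_\lambda^{\nu,M}f$ converges in~$L^1$ to a limit~$R_\lambda^{0,M}f$, with expected error at most~$C3^{CM}\nu^c$. For~$\nu\geq0$, let
\begin{equation*}
\Delta_M(\nu)\coloneqq\lambda^{-1}\int f-\int R^{\nu,M}_\lambda f\,.
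\end{equation*}
For~$\nu>0$, duality shows that~$\lambda\Delta_M(\nu)$ is the integral of~$f$ against the expectation of~$e^{-\lambda\tau_M}$ for the dual process. By~\eqref{e.increments} and Kolmogorov's criterion,~$\E[\Delta_M(\nu)]\leq C3^{-M}$. By Fatou's lemma, this also holds for~$\nu=0$, so~$\Delta_M(0)\to0$ almost surely. Let~$R_\lambda^0f$ be the increasing limit of~$R^{0,M}_\lambda f$. Its integral is~$\lambda^{-1}\int f$. Since~$\|R_\lambda^\nu f-R_\lambda^{\nu,M}f\|_{L^1}\leq\Delta_M(\nu)$, we have
\begin{equation*}
\|R_\lambda^\nu f-R^0_\lambda f\|_{L^1}\leq2\Delta_M(0)+2\|R_\lambda^{\nu,M}f-R_\lambda^{0,M}f\|_{L^1}\,.
\end{equation*}
This proves~(i). Choosing~$3^M$ comparable to a small negative power of~$\nu$ bounds the expectation of the left side by~$C\nu^c$.

\step{2} We prove~(ii). Let~$0<\nu'\leq\nu$ and~$g\coloneqq R^\nu_\lambda f-R^{\nu'}_\lambda f$. On a unit cube~$P$, interpolation and~\eqref{e.M} give
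\begin{equation}\label{e.interpolation}
\|g\|_{L^\infty(P)}\leq C\bigl(\cM_\nu(P)+\cM_{\nu'}(P)\bigr)\|g\|_{L^1(P)}^{1/(2d+1)}\,.
\end{equation}
By duality and~\eqref{e.increments}, we have~$\E\int(1+|x|)^2R^\nu_\lambda f\leq C$. Step~1 and the Cauchy--Schwarz inequality then give~$\E\int(1+|x|)|g|\leq C\nu^c$. By a union bound, the supremum of~$(1+|z|)^{-1/(2d+1)}\cM_\nu(z+\cu_0)$ over~$z\in\Z^d$ has a bounded~$q$th moment. Hence~$\E[\|g\|_{L^\infty(\Rd)}]\leq C\nu^c$. The analogue of~\eqref{e.interpolation} for~$R_\lambda^\nu f$ shows that this function vanishes at infinity. Let~$\nu'\to0$ to conclude.
\end{proof}

\subsection{The limiting process}

\begin{proof}[Proof of Theorem~\ref{t.A}]
Apply Proposition~\ref{p.resolvent} to rational~$\lambda$ and a countable dense set of functions. If~$\sum_k\nu_k^c<\infty$, then, almost surely,~$R_\lambda^{\nu_k}$ converges strongly on~$C_0(\Rd)$. The limits~$R_\lambda^0$ are positive, have norm at most~$\lambda^{-1}$, and satisfy the resolvent identity.

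\step{1} We show that they form the resolvent of a Feller semigroup. Let~$f\in C_c^\infty(\Rd)$,~$r=3^{-i}$,~$\lambda=r^{-1}$ and~$u\coloneqq\lambda R^\nu_\lambda f$. In this step the constants do not depend on~$i\geq0$. By~\eqref{e.increments}, we have~$\|u(x)-f(x)\|_q\leq Cr^{1/2}$ for every~$x$. Since~$|L_\nu u|\leq Cr^{-1}$, the estimate~\eqref{e.M} gives, on every cube~$P$ of side~$r$,
\begin{equation*}
\|u-f\|_{L^\infty(P)}\leq C\cM_\nu(P)\bigl(\|u-f\|_{\underline L^2(3P)}+r^{1/2}\bigr)\,.
\end{equation*}
The right side is at most~$Cr^{1/2}$ in~$L^{q/2}(\P)$. A union bound yields~$\E[\|u-f\|_{L^\infty(\cu_M)}]\leq C(M)r^{1/4}$, and this passes to~$\nu=0$. Almost surely,~$3^iR^0_{3^i}f$ therefore converges to~$f$ boundedly and pointwise, hence weakly in~$C_0(\Rd)$. The common range of the operators~$R_\lambda^0$ is thus dense, and the Hille--Yosida theorem gives a Feller semigroup~$(T_t)$. The same argument applies to each~$\nu>0$.

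\step{2} We prove~(i). Let~$f_R\in C_c(\Rd)$ take values in~$[0,1]$ and equal one on the ball of radius~$R$. By~\eqref{e.increments}, the expectation of~$1-R^\nu_1f_R$ tends to zero as~$R\to\infty$, uniformly in~$\nu$ and locally uniformly in space. Interpolating as in~\eqref{e.interpolation}, we see that the same holds for the expected supremum over each unit cube. This passes to~$\nu=0$, so~$(T_t)$ is conservative.

Strong convergence of Feller resolvents implies convergence of the processes in the Skorokhod topology whenever their starting points converge~\cite[Theorem~19.25]{Kallenberg}. The approximating paths are continuous, so the limit~$Z$ has continuous paths and the convergence holds in~$C([0,\infty),\Rd)$. Every sequence tending to zero has a subsequence with~$\sum_k\nu_k^c<\infty$, which gives convergence in probability.

The process~$(3^{-N}X_{3^{(2-\gamma)N}t})_{t\geq0}$ has diffusivity~$3^{-\gamma N}\nu$ and stream matrix~$3^{-\gamma N}\kk(3^N\,\cdot)$. The latter has the law of~$\kk$. This proves the last assertion of~(i).

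\step{3} We prove~(ii) and~(iii). Self-similarity follows by replacing~$N$ with~$N+1$ in~(i). Invariance of Lebesgue measure follows from~$\lambda\int R^0_\lambda f=\int f$. The inequality in~(iii) is the limit of~\eqref{e.variance}, since~\eqref{e.moments} gives uniform integrability. Finally,~\eqref{e.increments} implies that
\begin{equation*}
\E\Bigl[\mathbf E_0\Bigl[\sum_{i=1}^{2^k}|Z_{i2^{-k}}-Z_{(i-1)2^{-k}}|^2\Bigr]\Bigr]\leq C2^{-k\gamma/(2-\gamma)}\,.
\end{equation*}
The dyadic quadratic variation of~$Z$ on~$[0,1]$ therefore vanishes almost surely. This event has probability zero for every Brownian motion with nonzero covariance.
\end{proof}

\section{Anomalous dissipation}\label{s.dissipation}

It remains to prove Theorem~\ref{t.B}. If a datum is not dissipated, then it is transported deterministically by~$Z$. We exclude this by showing that particles which start close together reach common points very quickly.

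\begin{proof}[Proof of Theorem~\ref{t.B}]
\emph{Step 1.} We prove the convergence statements. Almost surely,~$\kk$ is continuous and grows sublinearly. Testing the equation with~$\vartheta^\nu$ times a cutoff function at scale~$R$, and letting~$R\to\infty$, gives uniqueness of finite-energy solutions and the identity
\begin{equation*}
2\nu\int_0^t\!\!\int_{\Rd}|\nabla\vartheta^\nu|^2=\|\vartheta_0\|_{L^2}^2-\|\vartheta^\nu(t)\|_{L^2}^2\,.
\end{equation*}
These solutions form a contraction semigroup on~$L^2(\Rd)$ with resolvent~$R^\nu_\lambda$. Since Lebesgue measure is invariant for~$Z$, the semigroup~$(T_t)$ is also a strongly continuous contraction semigroup on~$L^2(\Rd)$. By Proposition~\ref{p.resolvent}(i) and the maximum principle, almost surely~$R_1^\nu\to R_1^0$ strongly on~$L^2(\Rd)$ as~$\nu\to0$. The Trotter--Kato theorem gives~(i), and hence the equality in~(ii).

\step{2} We compare the laws from nearby points. Let~$\pi^\lambda_x$ be the law of~$Z$, started at~$x$, at an independent exponential time of rate~$\lambda$. Let~$P$ be a cube of side~$r\leq1$, and let~$\lambda\leq r^{-3/2}$ be rational. Apply~\eqref{e.M} to~$\lambda R_\lambda^{\nu_k}g$, where~$g\in C_c(\Rd)$,~$|g|\leq1$ and~$\nu_k=2^{-k}$. Letting~$k\to\infty$, we obtain
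\begin{equation}\label{e.TV}
\|\pi_x^\lambda-\pi_y^\lambda\|_{\mathrm{TV}}\leq C\cM_0(P)\bigl(|x-y|/r\bigr)^{1/2}\qquad\text{for }x,y\in P\,,
\end{equation}
where~$\cM_0(P)\coloneqq\liminf_k\cM_{\nu_k}(P)$. In particular,~$R_1^0$ maps bounded measurable functions to continuous functions.

By Fatou's lemma,~$\|\cM_0(P)\|_q\leq C$. Take~$r=9^{-i}$ and~$\lambda=r^{-3/2}$, and consider the cubes of side~$r$ with centers in~$\frac r3\Z^d$ which meet a given bounded set. By the Borel--Cantelli lemma, almost surely, they all satisfy~$\cM_0(P)\leq r^{-1/10}$ when~$i$ is large. Hence, for all large~$i$ and all~$x,y$ in the bounded set,
\begin{equation}\label{e.coupling}
|x-y|\leq r^{5/4}\quad\Longrightarrow\quad\|\pi_x^\lambda-\pi_y^\lambda\|_{\mathrm{TV}}\leq Cr^{1/40}\leq\tfrac12\,.
\end{equation}

\step{3} We prove strict dissipation. Suppose that~$\vartheta_0\neq0$ and~$\|T_{2t_0}\vartheta_0\|_{L^2}=\|\vartheta_0\|_{L^2}$ for some~$t_0>0$. By invariance of Lebesgue measure, every~$g\in L^2(\Rd)$ satisfies
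\begin{equation}\label{e.fluctuation}
\|g\|_{L^2}^2-\|T_tg\|_{L^2}^2=\int_{\Rd}\operatorname{var}_{\mathbf P_x}[g(Z_t)]\,dx\,.
\end{equation}
Thus~$\vartheta_0(Z_{2t_0})$ is~$\mathbf P_x$-almost surely constant for almost every~$x$. The same is true of~$f(Z_{2t_0})$, where~$f\coloneqq\indc_{\{|\vartheta_0|>a\}}$ and~$a>0$ is chosen so that~$0<\int f<\infty$. Hence~$\|T_tf\|_{L^2}=\|f\|_{L^2}$ for~$t\leq2t_0$.

The functions whose norm is preserved by~$T_{t_0}$ form the closed subspace~$\ker(I-T_{t_0}^*T_{t_0})$. It contains~$T_tf$ for~$t\leq t_0$, and therefore it contains
\begin{equation*}
u\coloneqq\int_0^{t_0}e^{-t}\,T_tf\,dt=R_1^0\bigl(f-e^{-t_0}T_{t_0}f\bigr)\,.
\end{equation*}
The function~$u$ is bounded and continuous, by Step~2, and it satisfies~$0<\int u<\infty$ and~$|T_tu-u|\leq Ct$. For~$t\leq t_0$, the variance of~$u(Z_t)$ under~$\mathbf P_x$ is continuous in~$x$, so it vanishes everywhere by~\eqref{e.fluctuation}. Consequently,~$|u(Z_t)-u(x)|\leq Ct$ holds~$\mathbf P_x$-almost surely. For~$\lambda\geq2/t_0$ and every~$x$, it follows that
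\begin{equation*}
\pi_x^\lambda\bigl(\{|u-u(x)|\leq2C/\lambda\}\bigr)\geq1-e^{-2}>\tfrac34\,.
\end{equation*}
If~$x$ and~$y$ are as in~\eqref{e.coupling}, then the two corresponding sets must intersect, and so~$|u(x)-u(y)|\leq4Cr^{3/2}$. Thus~$u$ is locally H\"older continuous with exponent~$\frac65$. It is therefore constant, which contradicts~$0<\int u<\infty$.
\end{proof}

\end{document}
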